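# Nonparametric Maximum Likelihood Estimation and Inference of Nonlinear Panel Models with Incidental Parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Kiefer–Wolfowitz, or Heckman–Singer, estimator, which maximizes a likelihood jointly over a common parameter and the distribution of the unit effects. Its consistency dates from 1956, but its limit distribution has been derived only in a few special models. We consider $n$ units observed $T$ times in a static or dynamic analytic model with a scalar effect. We prove that, if $T/\log^7 n\to\infty$: (i) the estimated common parameter is $\sqrt{nT}$-consistent and asymptotically normal, with no incidental parameter bias; (ii) estimated average effects are equivalent to those computed from the true effects; (iii) the profile likelihood ratio is asymptotically chi-square. The effects can be arbitrary bounded constants. We also show that some growth of $T$ is necessary, and that (i) fails for two-dimensional effects.

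*Keywords:* Incidental Parameters; Nonparametric Maximum Likelihood; Semiparametric Mixture; Panel Data; Profile Likelihood.

## 1 Introduction

The incidental parameter problem is among the oldest difficulties of likelihood theory. Neyman and Scott (1948) showed that maximum likelihood can be inconsistent for a parameter shared by all units when each unit also has a parameter of its own. This situation is routine in discrete choice, duration analysis, and longitudinal biostatistics.

A panel model with incidental parameters is defined by

$$
Z_{it}\mid Z_{i,t-1}\sim f(\,\cdot\mid Z_{i,t-1};\theta,\alpha_i),\qquad i=1,\dots,n,\quad t=1,\dots,T, \tag{1}
$$

where $\theta\in\mathbb R^d$ is the *common parameter* and $\alpha_i$ is the latent *effect* of unit $i$. The observation $Z_{it}$ may contain both outcomes and covariates.

Three remedies are in use. The first eliminates $\alpha_i$ by conditioning, which is possible only in special models such as the logit. The second estimates every $\alpha_i$ and then corrects the resulting $O(1/T)$ bias. A correction of order $k$ leaves a bias $O(T^{-k-1})$, so inference requires $n/T^{2k+1}\to0$. The third, due to Kiefer and Wolfowitz (1956), treats the effects as draws from an unknown distribution $G$ and maximizes the likelihood over $(\theta,G)$.

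The third method has no tuning parameter and has been widely applied since Heckman and Singer (1984). However, its standard errors and likelihood ratio tests are justified mainly by simulations. To our knowledge, no limit distribution is available even for the panel probit. This is the problem we address.

Our starting point is an idea of Barigozzi and Luciani (2019) for dynamic factor models. When each latent variable is measured many times, its conditional distribution concentrates. The E-step of the EM algorithm then reproduces the complete-data score, and the likelihood estimator behaves like an infeasible estimator built from the latent variables. The error is of order one over the number of measurements, which in (1) is exactly the order of the incidental parameter bias. We show that, when $G$ is estimated nonparametrically, these errors cancel across units.

We make three contributions. First, we prove that the Kiefer–Wolfowitz estimator of $\theta$ is asymptotically normal and correctly centered whenever $T/\log^7n\to\infty$. Thus $n$ may grow faster than any power of $T$, a range that no bias correction of fixed order reaches. Second, we justify inference on average effects and by profile likelihood ratios. Third, we show that neither the growth of $T$ nor the restriction to a scalar effect can be dropped.

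Section 2 reviews earlier work. Sections 3 and 4 present the estimator and the assumptions. Sections 5 and 6 contain the asymptotic results, Section 7 the counterexamples, and Section 8 concludes. All proofs are in the Appendix.

## 2 Related literature

Laird (1978) and Lindsay (1983) developed the computation and the geometry of the estimator. For fixed $T$, its limit distribution is known in models with special structure:

- (i) the Rasch model, where it can coincide with conditional maximum likelihood (Lindsay, Clogg, and Grego, 1991);
- (ii) the frailty, errors-in-variables, and symmetric scale mixture models of van der Vaart (1996), where the efficient score remains unbiased when $G$ is wrong (see also Murphy and van der Vaart, 2000).

In general, $\theta$ need not be identified for fixed $T$ (Chamberlain, 2010; Chernozhukov et al., 2013). Simulation evidence on the estimator is in Baker and Melino (2000) and Gaure, Røed, and Zhang (2007).

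For growing $T$, the literature has studied other estimators.

- (a) Li, Lindsay, and Waterman (2003) and Hahn and Newey (2004) remove the first-order bias of the fixed effects estimator.
- (b) Dhaene and Jochmans (2015), Dhaene and Weidner (2023), and Bonhomme, Jochmans, and Weidner (2024) construct corrections of higher order.
- (c) Arellano and Bonhomme (2009) relate the first-order bias of random effects estimators to the quality of the approximation of $G$.
- (d) Jiang, Wand, and Bhaskaran (2022) and Cui and Xu (2026) study marginal likelihood in mixed and latent variable models with many measurements per unit.

Approaches (a) and (b) typically allow vector effects and unmodeled dependence between effects and covariates, which we do not. None of (a)–(d) gives the limit law of the Kiefer–Wolfowitz estimator.

Our proofs borrow three further devices. Nearly unbiased scores of high order go back to Waterman and Lindsay (1996) and are central in Bonhomme, Jochmans, and Weidner (2024). Estimating Taylor terms by products over separate subsamples follows Koltchinskii and Li (2023). Covering mixtures by moment matching is due to Ghosal and van der Vaart (2001), and the treatment of non-random effects through their average density follows Zhang (2009).

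### Notation

We write $|\cdot|$ for the Euclidean or operator norm, $\gamma=(\theta,\alpha)$, and $\nabla$ for the gradient in $\gamma$. Expectation under (1) is $\mathrm E_\gamma$. For a function of one transition, $\bar{\mathrm E}_\gamma$ is its stationary expectation. The positive constants $K$ and $c$ may change between occurrences and never depend on $n$, $T$, or the true values. Inequalities are meant for all large $n$. Finally,

$$
L=\log(nT),\qquad \delta=\sqrt{L/T},\qquad \mathcal H=\sqrt T\,L^{3/2},\qquad \epsilon_n=(L^7/T)^{1/4}.
$$

Note that $T\delta^2=L$, $\ \delta\le\epsilon_n$, and $L\sqrt{n\mathcal H}=\sqrt{nT}\,\epsilon_n$.

## 3 Estimation via nonparametric maximum likelihood

Let $\Gamma=\Theta\times\mathsf A$, where $\Theta\subset\mathbb R^d$ is compact and convex and $\mathsf A$ is a compact interval. All units start from a fixed state $z_0$. This may be an artificial state, in which case $f(\cdot\mid z_0;\gamma)$ is the density of the first observation.

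For a path $\mathbf z=(z_1,\dots,z_T)$ set

$$
\lambda_t(\gamma)=\log f(z_t\mid z_{t-1};\gamma),\qquad p_\gamma(\mathbf z)=\exp\sum_{t=1}^T\lambda_t(\gamma),\qquad p_{\theta,G}=\int p_{\theta,\alpha}\,dG(\alpha).
$$

Let $Z_i$ be the path of unit $i$. The profile log-likelihood is

$$
\ell_n(\theta)=\max_G\sum_{i=1}^n\log p_{\theta,G}(Z_i), \tag{2}
$$

where $G$ ranges over all distributions on $\mathsf A$. Let $\widehat G_\theta$ be any maximizer in (2), let $\widehat\theta$ be any maximizer of $\ell_n$ on $\Theta$, and put $\widehat G=\widehat G_{\widehat\theta}$. These exist by compactness.

For a function $V(\mathbf z;\gamma)$, the E-step computes

$$
\langle V\rangle_{\theta,G}(\mathbf z)=\frac{\int V(\mathbf z;\theta,\alpha)\,p_{\theta,\alpha}(\mathbf z)\,dG(\alpha)}{p_{\theta,G}(\mathbf z)} .
$$

We use two first-order conditions.

**Moving mass.** Mixing $\widehat G_\theta$ with a point mass cannot increase the likelihood, so

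$$
\frac1n\sum_{i=1}^n\frac{p_{\theta,\alpha}(Z_i)}{p_{\theta,\widehat G_\theta}(Z_i)}\le1\qquad\text{for all }\alpha\in\mathsf A. \tag{3}
$$

The left side integrates to one under $\widehat G_\theta$, so equality holds on its support. Hence, for any continuous function $\tau$ of $\alpha$ alone,

$$
\int\tau\,d\widehat G_\theta=\frac1n\sum_{i=1}^n\langle\tau\rangle_{\theta,\widehat G_\theta}(Z_i). \tag{4}
$$

**Moving the support.** Suppose that $\theta$ and the support of $\widehat G_\theta$ are interior, and let $h:\mathsf A\to\mathbb R^d$ be continuous. Replace $\theta$ by $\theta+s$ and each support point $\alpha$ by $\alpha+h(\alpha)'s$. The resulting log-likelihood is a smooth lower bound for $\ell_n(\theta+s)$, with equality at $s=0$. Its gradient at $s=0$ is

$$
\sum_{i=1}^n\langle U\rangle_{\theta,\widehat G_\theta}(Z_i),\qquad\text{where }U(\mathbf z;\gamma)=\{\partial_\theta+h(\alpha)\partial_\alpha\}\log p_\gamma(\mathbf z). \tag{5}
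$$

Therefore (5) vanishes at an interior maximizer of $\ell_n$. It also gives the derivative of $\ell_n$ along a line wherever that derivative exists.

## 4 The panel model

**Assumption 1 (Analytic transition density).** The density $f$ is taken with respect to a probability measure $\nu$. There are $\rho,K_0>0$ and a measurable function $M\ge1$ such that:

- (a) for all $z,z'$, the map $\gamma\mapsto\log f(z'\mid z;\gamma)$ extends holomorphically to the complex $\rho$-neighborhood of $\Gamma$, where its modulus is at most $M(z')$;
- (b) $\int e^{M(z')/K_0}f(z'\mid z;\gamma)\,\nu(dz')\le2$ for all $z$ and all $\gamma\in\Gamma$.

This covers the Neyman–Scott normal model. With bounded covariates, it also covers static and dynamic probit and logit models, Poisson regression, and the Weibull mixed proportional hazard model with repeated spells censored at a fixed time. It does not cover linear autoregressions with an unbounded state.

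The covariates may depend on the previous observation, through a density bounded above and away from zero. If this density is free of $\gamma$, it cancels from the estimator and need not be known. Any direct dependence of the covariates on $\alpha_i$ must be part of $f$.

Assumption 1 makes each chain uniformly ergodic (Lemma B.1), so $\bar{\mathrm E}_\gamma$ is well defined.

**Assumption 2 (Identification).** There is $c_0>0$ such that $\bar{\mathrm E}_{\gamma^*}[\lambda(\gamma^*)-\lambda(\gamma)]\ge c_0|\gamma-\gamma^*|^2$ for all $\gamma,\gamma^*\in\Gamma$.

By compactness, this holds if a long path of one unit identifies $\gamma$ and the Fisher information is nonsingular. The mixture model need not be identified for any finite $T$.

**Assumption 3 (True values and rates).**

- (a) The units are independent and follow (1) with parameters $\gamma_i=(\theta_0,\alpha_i)$. These lie in a fixed compact subset of the interior of $\Gamma$ and may depend on $n$.
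- (b) $n\to\infty$ and $T/\log^7n\to\infty$.

Part (b) gives $\epsilon_n\to0$ and puts no upper bound on $T$. By part (a), our results are uniform in the true values. Conditioning then extends them to random effects with any distribution on a compact subset of the interior of $\mathsf A$, whether discrete, continuous, or singular.

## 5 Asymptotic properties

Let $J(\gamma)=-\bar{\mathrm E}_\gamma\nabla^2\lambda(\gamma)$. With the blocks of $J$ evaluated at $(\theta_0,a)$, define

$$
h(a)=-J_{\theta\alpha}/J_{\alpha\alpha},\qquad \mathcal I(a)=J_{\theta\theta}-J_{\theta\alpha}J_{\alpha\theta}/J_{\alpha\alpha}.
$$

From now on, $U$ in (5) uses this $h$. Put

$$
U_i=U(Z_i;\gamma_i),\qquad \Delta_n=\frac1{\sqrt{nT}}\sum_{i=1}^nU_i,\qquad \bar{\mathcal I}=\frac1n\sum_{i=1}^n\mathcal I(\alpha_i).
$$

Thus $U_i$ is the efficient score evaluated at the unobserved true effect.

**Proposition 1 (Common parameter).** *Under Assumptions 1–3:*

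- *(a) $\sqrt{nT}(\widehat\theta-\theta_0)=\bar{\mathcal I}^{-1}\Delta_n+O_p(\epsilon_n)$;*
- *(b) $\sqrt{nT}\,\bar{\mathcal I}^{1/2}(\widehat\theta-\theta_0)\xrightarrow{d}\mathcal N(0,I_d)$.*

The variance is that of the fixed effects estimator, but the bias is absent. It is also the asymptotic Cramér–Rao bound of the submodel $(\theta_0+s,\ \alpha_i+h(\alpha_i)'s)_{i\le n}$, whose score is $\sum_iU_i$.

The proof introduces a statistic $R_\theta(\mathbf z)$, affine in $\theta$, and splits the equation obtained by setting (5) to zero:

$$
0=\underbrace{\sum_iU_i}_{O_p(\sqrt{nT})}
+\underbrace{\sum_i(R_{\widehat\theta}-R_{\theta_0})(Z_i)}_{\approx\,-nT\bar{\mathcal I}(\widehat\theta-\theta_0)}
+\underbrace{\sum_i\{R_{\theta_0}(Z_i)-U_i\}}_{O_p(L\sqrt n)}
+\underbrace{\sum_i(\langle U\rangle_{\widehat\theta,\widehat G}-R_{\widehat\theta})(Z_i)}_{O_p(L\sqrt{n\mathcal H})}. \tag{6}
$$

First, condition (3) forces the conditional distribution of each effect to concentrate within $O(\delta)$ of $\alpha_i$, however irregular $\widehat G$ is. So each summand in the last two terms is $O(L)$. This is the mechanism of Barigozzi and Luciani (2019). On its own it would require $nL^2/T\to0$.

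Second, we construct $R_\theta$ so that it is almost exactly unbiased for every value of the effect (Lemma C.1). The summands of the last term then have mean close to zero under the *fitted* mixture.

Third, a bounded statistic cannot have a sample mean far from its fitted mean. Otherwise, tilting the fitted density would produce a likelihood too large to occur by chance (Lemma C.3). The price is the entropy of the class of mixtures, which is $O(\mathcal H)$ (Lemma C.2). It suffices that this entropy is small compared with $T/L^2$.

The same argument applies to averages over the effects, such as average partial effects.

**Proposition 2 (Average effects).** *Let $\tau:\Gamma\to\mathbb R$ have a bounded holomorphic extension to a complex neighborhood of $\Gamma$. Under Assumptions 1–3,*

$$
\sqrt n\left\{\int\tau(\widehat\theta,\alpha)\,d\widehat G(\alpha)-\frac1n\sum_{i=1}^n\tau(\theta_0,\alpha_i)\right\}=O_p(\epsilon_n).
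$$

Suppose in particular that $\theta_0$ is fixed and the effects are i.i.d. with law $G_0$. Then the plug-in estimator is $\sqrt n$-asymptotically normal around $\int\tau(\theta_0,\alpha)\,dG_0$, with variance $\mathrm{Var}_{G_0}\tau(\theta_0,\alpha)$, exactly as if the effects were observed.

## 6 Inference

Tests and confidence regions for $\theta$ can be read off the profile likelihood, without estimating $\bar{\mathcal I}$.

**Proposition 3 (Likelihood ratio).** *Under Assumptions 1–3:*

*(a) for every fixed $w_0>0$,*

$$
\sup_{|w|\le w_0}\left|\ell_n\!\left(\theta_0+\tfrac{w}{\sqrt{nT}}\right)-\ell_n(\theta_0)-w'\Delta_n+\tfrac12w'\bar{\mathcal I}w\right|=o_p(1);
$$

*(b) if $\theta_0$ satisfies $k\ge1$ independent affine restrictions and $\check\theta$ maximizes $\ell_n$ subject to them, then $2\{\ell_n(\widehat\theta)-\ell_n(\check\theta)\}\xrightarrow{d}\chi^2_k$.*

The number of support points of $\widehat G$ plays no role in the degrees of freedom.

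## 7 Necessity of the assumptions

**Proposition 4 (Short panels and vector effects).**

- *(a) There is a model satisfying Assumptions 1 and 2 in which $\theta$ is not identified for any fixed $T$. In this model there is a sequence $T\to\infty$ along which no estimator is uniformly $\sqrt{nT}$-consistent.*
- *(b) Let $Z_{it}\sim\mathcal N(\alpha_i,\theta I_2)$ be independent, with $\Theta=[1/2,2]$, $\mathsf A=[-1,2]^2$, and $\theta_0=1$. There are effects in $[0,1]^2$ and a sequence with $T$ proportional to $n$ such that $\liminf\mathrm P(\widehat\theta<\theta_0)>1/2$.*

The model in part (b) satisfies all our assumptions except that the effect is scalar. In two dimensions the entropy of the mixtures grows like $T$ rather than $\sqrt T$, and the estimator overfits enough to bring the bias back.

## 8 Concluding remarks

In analytic panel models with a scalar effect, the Kiefer–Wolfowitz estimator removes the incidental parameter bias by itself, once the panel length exceeds a power of $\log n$. Its usual likelihood ratio inference is then valid.

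We do not claim that the exponent 7 is optimal. We also leave open effects with unbounded support, and the limit law at fixed $T$ in general models where $\theta$ happens to be identified.

---

# Appendix

Let $\Pi(a)=[\,I_d\ \ h(a)\,]$, so that $U(\mathbf z;\gamma)=\Pi(\alpha)\sum_t\nabla\lambda_t(\gamma)$ and

$$
\Pi(a)J(\theta_0,a)=[\,\mathcal I(a)\ \ 0\,].
$$

To treat Propositions 1 and 2 together, we work with the $(d+1)$-vector

$$
V(\mathbf z;\gamma)=\begin{pmatrix}U(\mathbf z;\gamma)\\ T\delta\,\tau(\theta_0,\alpha)\end{pmatrix},
$$

taking $\tau=0$ when it is not needed. A *window* is a set of consecutive indices in $\{1,\dots,T\}$.

## A Proof of main results

### A.1 Proof of Proposition 1

Each $U_i$ is a sum of martingale differences with bounded fourth moments. Lemma B.1 gives $\mathrm{Var}\,U_i=T\mathcal I(\alpha_i)+O(1)$, and Burkholder's inequality gives $\mathrm E|U_i|^4\le KT^2$. The eigenvalues of $\bar{\mathcal I}$ lie in $[2c_0,K]$. By Lyapunov's theorem,

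$$
\bar{\mathcal I}^{-1/2}\Delta_n\xrightarrow{d}\mathcal N(0,I_d). \tag{A.1}
$$

Work on the event $\Omega_n$ of Lemma C.4. By parts (i) and (ii) of that lemma, $|\widehat\theta-\theta_0|\le B\delta$ and the support of $\widehat G$ is interior. So (5) vanishes at $\widehat\theta$. Since $\ell_n(\widehat\theta)\ge\ell_n(\theta_0)$, part (iii) applies. With $\widehat w=\sqrt{nT}(\widehat\theta-\theta_0)$, its first $d$ coordinates give

$$
|\Delta_n-\bar{\mathcal I}\widehat w|\le K(\delta|\widehat w|+\epsilon_n).
$$

As $\delta\to0$, we obtain $\widehat w=O_p(1)$, and then part (a). Part (b) follows from (A.1). $\square$

### A.2 Proof of Proposition 2

Divide the last coordinate of Lemma C.4(iii) by $nT\delta$ and use (4):

$$
\left|\int\tau(\theta_0,\alpha)\,d\widehat G-\frac1n\sum_i\tau(\gamma_i)\right|\le K\left(|\widehat\theta-\theta_0|+\frac{\epsilon_n}{\sqrt{nL}}\right).
$$

Replacing $\theta_0$ by $\widehat\theta$ in the integral costs at most $K|\widehat\theta-\theta_0|$. Proposition 1 and $T^{-1/2}\le\epsilon_n$ complete the proof. $\square$

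### A.3 Proof of Proposition 3

Fix $w_1\ge w_0$ and work on $\Omega_n\cap\{|\Delta_n|\le w_1\}$. For $|w|\le w_0$ and $s\in[0,1]$ put

$$
\omega(s)=\ell_n(\theta_0+sw/\sqrt{nT})-\ell_n(\theta_0).
$$

This function is Lipschitz, because $|\nabla\log p_\gamma(Z_i)|\le KT$ on $\Omega_n$. By (5) and Lemma C.4, at almost every $s$ with $\omega(s)\ge-\mathcal H$,

$$
\omega'(s)=w'\Delta_n-s\,w'\bar{\mathcal I}w+O(\epsilon_n),
$$

uniformly in $w$. Hence $\omega$ is bounded by a constant up to the first time it reaches $-\mathcal H$. Since $\mathcal H\to\infty$, it never does. Integrating over $[0,1]$ and letting $w_1\to\infty$ proves (a).

For (b), write the restricted set as $\Theta\cap(\theta_0+\mathcal S)$, where $\mathcal S$ is a subspace of codimension $k$. Since $\ell_n(\check\theta)\ge\ell_n(\theta_0)$, Lemma C.4 applies at $\check\theta$, and there (5) is orthogonal to $\mathcal S$. Taking the inner product of Lemma C.4(iii) with $\check\theta-\theta_0$ shows that $\sqrt{nT}(\check\theta-\theta_0)=O_p(1)$.

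By (a), $2\{\ell_n(\widehat\theta)-\ell_n(\check\theta)\}$ therefore equals

$$
\max_{w\in\mathbb R^d}(2w'\Delta_n-w'\bar{\mathcal I}w)-\max_{w\in\mathcal S}(2w'\Delta_n-w'\bar{\mathcal I}w)+o_p(1).
$$

The difference of maxima is the squared norm of the projection of $\bar{\mathcal I}^{-1/2}\Delta_n$ on a deterministic $k$-dimensional subspace. Now apply (A.1). $\square$

### A.4 Proof of Proposition 4

(a) Let $Z_{it}$ be a pair of independent Bernoulli variables with success probabilities $\alpha$ and $\theta e^{-\alpha}$, independent over $t$. Take $\Theta=\mathsf A=[1/4,3/4]$. The probabilities stay away from $0$ and $1$ and are a bi-Lipschitz function of $\gamma$, so Assumptions 1 and 2 hold. Let $\theta_0=1/2$ and let $G_0$ be uniform on $[1/3,2/3]$.

The law $p_{\theta,G}$ depends on $(\theta,G)$ only through the numbers $\theta^k\int\alpha^je^{-k\alpha}\,dG$, for $0\le j,k\le T$. The functions $\alpha^je^{-k\alpha}$ are linearly independent, so their Gram matrix in $L^2(G_0)$ is invertible. We can thus produce any small change of their integrals by multiplying the density of $G_0$ by one plus a small linear combination of them.

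For $\theta_T\ne\theta_0$ close enough to $\theta_0$, choose the change that multiplies each integral by $(\theta_0/\theta_T)^k$. This preserves total mass and gives a distribution $G_T$ with $p_{\theta_T,G_T}=p_{\theta_0,G_0}$.

Now let $T\to\infty$ so slowly that $\sqrt n\,|\theta_T-\theta_0|\to\infty$. With i.i.d. effects, the two models generate the same data. No estimator can be $\sqrt{nT}$-consistent under both.

(b) Let $n=m^2$, let the $\alpha_i$ be the points of $\{1/m,\dots,1\}^2$, and let $T=b^2n$ for a large fixed integer $b$. Put

$$
\tilde\theta=\frac1{2nT}\sum_{i,t}|Z_{it}-\bar Z_i|^2,\qquad F_G(\beta)=\frac1n\sum_i\log\int e^{-\beta T|\alpha-\bar Z_i|^2/2}\,dG(\alpha).
$$

With $\beta=1/\theta$, the log-likelihood divided by $n$ is $T\log\beta-\beta T\tilde\theta+F_G(\beta)$, up to a constant. The function $F_G$ is convex and nonincreasing. Since $2nT\tilde\theta$ is $\chi^2_{2n(T-1)}$, we have $\sqrt{nT}(\tilde\theta-1)\xrightarrow{d}\mathcal N(-1/b,1)$.

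The following statements hold with probability tending to one. The empirical distribution of the $\bar Z_i$ is feasible, so $F_{\widehat G}(\widehat\beta)\ge-\log n$. If $\widehat\beta<2$, the derivative in $\beta$ at the maximum is nonpositive. If $\widehat\beta=2$, then $\widehat\theta\le\tilde\theta$. In both cases, convexity and $\widehat\beta\ge1/2$ give

$$
T(\widehat\theta-\tilde\theta)\le-F_{\widehat G}'(\widehat\beta)\le4\{F_{\widehat G}(1/4)+\log n\}. \tag{A.2}
$$

To bound the right side, set $y_i=\sqrt T\alpha_i$, $\ \xi_i=\sqrt T(\bar Z_i-\alpha_i)$, and $k_i(x)=e^{-|x-y_i-\xi_i|^2/8}$. Let $w_i=1$ if $|\xi_i|\le b/10$, and $w_i=e^{-|\xi_i|^2/8}$ otherwise. By Jensen's inequality, for every $G$,

$$
F_G(1/4)+\log n\le\log\sup_x\sum_iw_ik_i(x)-\frac1n\sum_i\log w_i .
$$

The $y_i$ form a lattice with spacing $b$. At most one lies at distance less than $b/2$ from $x$, and its term is at most one. Every other term is at most $e^{-|x-y_i|^2/16}$. The average of $-\log w_i$ converges in probability to $\mathrm E[|\xi|^2;|\xi|>b/10]/8$, with $\xi\sim\mathcal N(0,I_2)$.

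For large $b$, the right side is therefore at most $1/8$. Then (A.2) gives $\widehat\theta\le\tilde\theta+1/(2T)$, so that $\liminf\mathrm P(\widehat\theta<1)\ge\mathrm P\{\mathcal N(0,1)<1/(2b)\}>1/2$. $\square$

## B General lemmas

By Cauchy's estimates, the derivatives of $\lambda_t$ up to order three are bounded by $KM(z_t)$ on the complex $\rho/2$-neighborhood of $\Gamma$. Let $Q_\gamma$ denote the transition kernel.

**Lemma B.1.** *Under Assumptions 1 and 2:*

- *(i) each $Q_\gamma$ has a stationary law $\pi_\gamma$, and $\sup_z\|Q_\gamma^k(z,\cdot)-\pi_\gamma\|_{TV}\le\eta^k$ for a fixed $\eta<1$;*
- *(ii) for a fixed $\rho_1>0$ and each $\gamma^*\in\Gamma$, the function $S(\gamma,\gamma')=\bar{\mathrm E}_\gamma\nabla\lambda(\gamma')$ extends holomorphically, with bound $K$, to complex $\gamma,\gamma'$ within $\rho_1$ of $\gamma^*$;*
- *(iii) $S(\gamma,\gamma)=0$, and on the diagonal $\partial_\gamma S=-\partial_{\gamma'}S=J(\gamma)=\bar{\mathrm E}_\gamma[\nabla\lambda\nabla\lambda']\succeq2c_0I_{d+1}$.*

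*In particular, $h$ and $\mathcal I$ extend to bounded holomorphic functions on a disc of fixed radius around each point of $\mathsf A$.*

**Proof.** Since $f\ge e^{-M}$, every kernel dominates the fixed measure $e^{-M}\nu$. Doeblin's argument gives (i).

For complex $\gamma$ close enough to $\gamma^*$,

$$
|f_\gamma/f_{\gamma^*}-1|\le K|\gamma-\gamma^*|\,Me^{M/(2K_0)} .
$$

By Assumption 1(b), $Q_\gamma$ is therefore a holomorphic family of operators on bounded functions, with $\|Q_\gamma-Q_{\gamma^*}\|\le K|\gamma-\gamma^*|$. For the same reason, $z\mapsto\int\nabla\lambda(\gamma')f_\gamma(z'\mid z)\,\nu(dz')$ is bounded and holomorphic in $(\gamma,\gamma')$.

Let $N=\sum_{k\ge0}(Q_{\gamma^*}^k-\pi_{\gamma^*})$, a bounded operator by (i). For $\gamma\in\Gamma$ we have $\pi_\gamma-\pi_{\gamma^*}=\pi_\gamma(Q_\gamma-Q_{\gamma^*})N$. Hence

$$
\pi_\gamma=\pi_{\gamma^*}\sum_{j\ge0}\{(Q_\gamma-Q_{\gamma^*})N\}^j,
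$$

and the series converges on a complex ball of fixed radius. This proves (ii).

Differentiating $\int f_\gamma\,d\nu=1$ once and twice gives $S(\gamma,\gamma)=0$ and the information equality. Differentiating $S(\gamma,\gamma)=0$ gives $\partial_\gamma S=-\partial_{\gamma'}S$. The lower bound follows from a second-order expansion in Assumption 2, and extends to the boundary by continuity. $\square$

**Lemma B.2.** *Under Assumptions 1–3, for every $\kappa>0$ there is $K$ with the following property. Let $\mathcal E(\gamma^*)$ be the set of paths such that, for all windows $W$ with $|W|\ge L$, all $\gamma\in\Gamma$, and $j=1,2$,*

$$
\sum_{t\in W}M(z_t)\le K|W|,\qquad \Big|\sum_{t\in W}\nabla^j\lambda_t(\gamma)-|W|\,\bar{\mathrm E}_{\gamma^*}\nabla^j\lambda(\gamma)\Big|\le K\sqrt{|W|L}. \tag{B.1}
$$

*Then $\mathrm P_{\gamma^*}\{\mathcal E(\gamma^*)\}\ge1-e^{-\kappa L}$ for all $\gamma^*\in\Gamma$. Moreover, on $\mathcal E(\gamma^*)$, for $|W|\ge T/3$ and all $\gamma\in\Gamma$,*

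$$
-K(L+T|\gamma-\gamma^*|^2)\le\sum_{t\in W}\{\lambda_t(\gamma)-\lambda_t(\gamma^*)\}\le KL-cT|\gamma-\gamma^*|^2. \tag{B.2}
$$

**Proof.** Let $g_t=g(Z_{t-1},Z_t)$ with $|g(z,z')|\le KM(z')$. Its conditional mean $\bar g(z)$ is bounded, and so is $w=N\bar g$. Writing $Q=Q_{\gamma^*}$ and $\pi=\pi_{\gamma^*}$, we have $w-Qw=\bar g-\pi\bar g$. Therefore

$$
g_t-\pi\bar g=\big[g_t-\bar g(Z_{t-1})+w(Z_t)-Qw(Z_{t-1})\big]+w(Z_{t-1})-w(Z_t).
$$

The bracket is a conditionally sub-exponential martingale difference, and the rest telescopes. By Bernstein's inequality, for $|W|\ge L$ the sum over $W$ exceeds $K'\sqrt{|W|L}$ in absolute value with probability at most $2e^{-\kappa'L}$. Here $\kappa'$ can be made arbitrarily large by increasing $K'$.

Apply this to $M$ and to the entries of $\nabla^j\lambda(\gamma)$, for all windows and all $\gamma$ in a grid of mesh $1/T$. There are polynomially many cases in $T\le e^L$, so a union bound applies. The first inequality of (B.1) extends the second from the grid to $\Gamma$.

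Integrating the case $j=1$ along the segment from $\gamma^*$ to $\gamma$ shows that the sum in (B.2) equals

$$
-|W|\,\bar{\mathrm E}_{\gamma^*}[\lambda(\gamma^*)-\lambda(\gamma)]+O(\sqrt{TL}\,|\gamma-\gamma^*|).
$$

The expectation lies between $c_0|\gamma-\gamma^*|^2$ and $K|\gamma-\gamma^*|^2$. Young's inequality gives (B.2). $\square$

## C Lemmas necessary for proving Propositions 1–3

Assumptions 1–3 hold throughout this section.

**Lemma C.1 (A nearly unbiased statistic).** *There are a choice of $\kappa\ge2$ in Lemma B.2 and statistics $R(\mathbf z)\in\mathbb R^{d+1}$ and $\Lambda(\mathbf z)\in\mathbb R^{(d+1)\times d}$, with $|\Lambda|\le KT$, such that $R_\theta=R-\Lambda(\theta-\theta_0)$ has the following properties. For each fixed $B$ and all $\gamma=(\theta,\alpha)\in\Gamma$ with $|\theta-\theta_0|\le B\delta$:*

*(i) if $\mathbf z\in\mathcal E(\gamma^*)$ and $|\gamma-\gamma^*|\le B\delta$, then*

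$$
|V(\mathbf z;\gamma)-R_\theta(\mathbf z)|\le KL,\qquad \Big|\Lambda(\mathbf z)-T\tbinom{\mathcal I(\alpha)}{0}\Big|\le KT\delta;
$$

*(ii) $\big|\mathrm E_\gamma[V(\cdot\,;\gamma)-R_\theta]\big|\le KT\delta|\theta-\theta_0|+e^{-L}$;*

*(iii) $\mathrm E_\gamma\big[|V(\cdot\,;\gamma)-R_\theta|^2;\ \mathcal E(\gamma)^c\big]\le e^{-2L}$.*

*The constants in (i) and (ii) may depend on $B$.*

**Proof.** *Step 1: power series.* For $a\in\mathsf A$ define

$$
u_t(a)=\Pi(a)\nabla\lambda_t(\theta_0,a),\qquad v_t(a)=\partial_\alpha\lambda_t(\theta_0,a),
$$

with stationary means $m_a(\gamma)=\bar{\mathrm E}_\gamma u(a)$ and $\mu_a(\gamma)=\bar{\mathrm E}_\gamma v(a)$. By Lemma B.1, both means are holomorphic near $(\theta_0,a)$ and vanish at that point. There, $\nabla m_a=[\,\mathcal I(a)\ \ 0\,]$ and $\partial_\alpha\mu_a\ge2c_0$.

Hence $\alpha\mapsto\mu_a(\theta_0,\alpha)$ has a holomorphic inverse on a disc whose radius does not depend on $a$. For $\alpha$ near $a$ we can write

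$$
m_a(\theta_0,\alpha)=\sum_{k\ge2}c_k(a)\,\mu_a(\theta_0,\alpha)^k,\qquad \tau(\theta_0,\alpha)=\sum_{k\ge0}e_k(a)\,\mu_a(\theta_0,\alpha)^k,
$$

with real coefficients satisfying $|c_k|+|e_k|\le K^{k+1}$ and $e_0(a)=\tau(\theta_0,a)$. The first series starts at $k=2$ because $\partial_\alpha m_a(\theta_0,a)=0$.

The function $m_a-\sum_kc_k\mu_a^k$ vanishes on $\{\theta=\theta_0\}$ and has $\theta$-derivative $\mathcal I(a)$ at $(\theta_0,a)$. So, for $|\gamma-(\theta_0,a)|\le K\delta$,

$$
\begin{aligned}
m_a(\gamma)-\sum_{k\ge2}c_k(a)\mu_a(\gamma)^k&=\mathcal I(a)(\theta-\theta_0)+O(\delta|\theta-\theta_0|),\\
\sum_{k\ge0}e_k(a)\mu_a(\gamma)^k&=\tau(\theta_0,\alpha)+O(|\theta-\theta_0|).
\end{aligned}\tag{C.1}
$$

*Step 2: definition.* Let $q=\lceil L\rceil$, and let $g$ be an integer with $L\le g=O(L)$, fixed in Step 3. Put

$$
H_1=\{g+1,\dots,\lfloor T/2\rfloor\},\qquad H_2=\{\lfloor T/2\rfloor+g+1,\dots,T\}.
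$$

For $r=1,2$, let $a_r$ be the smallest maximizer of $\sum_{t\in H_{3-r}}\lambda_t(\theta_0,\cdot)$ over a grid in $\mathsf A$ of mesh $1/T$.

For each $k\le q$, choose $k$ windows inside $H_r$, separated by $g$ indices and each of length at least $T/(3k)$. This is possible because $qg=O(L^2)=o(T)$. Let $P_{rk}$ be the product of the $k$ averages of $v_t(a_r)$ over these windows, and let $P_{r0}=1$. Define

$$
R=\begin{pmatrix}\displaystyle\sum_{r=1}^2\Big\{\sum_{t\in H_r}u_t(a_r)-|H_r|\sum_{k=2}^qc_k(a_r)P_{rk}\Big\}\\[8pt] \displaystyle T\delta\sum_{k=0}^qe_k(a_1)P_{1k}\end{pmatrix},\qquad
\Lambda=\begin{pmatrix}\displaystyle\sum_{r=1}^2|H_r|\,\mathcal I(a_r)\\ 0\end{pmatrix}.
$$

*Step 3: moments and proof of (iii).* We have $|u_t|+|v_t|\le KM(Z_t)$ and $\mathrm E[M(Z_t)^4\mid Z_{t-1}]\le K$. Jensen's inequality within windows and successive conditioning give $\mathrm E P_{rk}^4\le K^k$.

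Thus $V-R_\theta$, and every term in the definition of $R$, has fourth moment at most $e^{K_1L}$, where $K_1$ does not depend on $g$ or $B$. Enlarge $K_1$ so that, for all $a\in\mathsf A$ and $\gamma\in\Gamma$,

$$
T\Big\{|m_a(\gamma)|+|\mathcal I(a)(\theta-\theta_0)|+|\tau(\theta_0,\alpha)|+\sum_{k\le q}(|c_k|+|e_k|)|\mu_a(\gamma)|^k\Big\}\le e^{K_1L}. \tag{C.2}
$$

Now fix $\kappa=K_1+10$, and choose $g$ with $\eta^g\le e^{-\kappa L}$. Part (iii) follows from Lemma B.2 and the Cauchy–Schwarz inequality.

*Step 4: proof of (i).* Compare $a_r$ with the grid point nearest to $\alpha^*$. By (B.2), $|a_r-\alpha^*|\le K\delta$. This gives the bound on $\Lambda$, since $g=O(T\delta)$.

By (B.1) and Lemma B.1, for all $\gamma'\in\Gamma$ within $K\delta$ of $\gamma^*$,

$$
\sum_{t\in H_r}\nabla\lambda_t(\gamma')=O(T\delta),\qquad \sum_{t\in H_r}\nabla^2\lambda_t(\gamma')=-|H_r|\,J(\theta_0,a_r)+O(T\delta).
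$$

Replace $\Pi(\alpha)$ by $\Pi(a_r)$, expand around $(\theta_0,a_r)$, and use $T\delta^2=L$:

$$
\Pi(\alpha)\sum_{t\in H_r}\nabla\lambda_t(\gamma)=\sum_{t\in H_r}u_t(a_r)-|H_r|\,\mathcal I(a_r)(\theta-\theta_0)+O(L).
$$

The $2g$ indices outside $H_1\cup H_2$ contribute $O(L)$ to $U$, by the first inequality in (B.1).

Each average entering $P_{rk}$ is at most $K\sqrt k\,\delta$ in absolute value, again by (B.1). Since $\sqrt q\,\delta\to0$,

$$
T\sum_{k=2}^q|c_kP_{rk}|\le KT\delta^2,\qquad \sum_{k=1}^q|e_kP_{1k}|\le K\delta .
$$

Finally, $|e_0(a_1)-\tau(\theta_0,\alpha)|\le K\delta$. Together these bounds prove (i).

*Step 5: proof of (ii).* Each term of $R$ involves the window $H_{3-r}$, which determines $a_r$, and at most $q$ other windows. Each of these windows is preceded by at least $g$ indices that the term does not use.

Consider the modified law under which the data in $H_{3-r}$ keep their distribution, while the other windows are stationary and independent of $H_{3-r}$ and of each other. By Lemma B.1(i), it is within total variation $(q+2)\eta^g$ of the true law. The moment bounds of Step 3 hold under both laws. For two laws $P,P'$ and any $X$,

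$$
|\mathrm E_PX-\mathrm E_{P'}X|\le\{2\|P-P'\|_{TV}\,(\mathrm E_PX^2+\mathrm E_{P'}X^2)\}^{1/2}.
$$

Under the modified law and given $a_r$, the mean of $u_t(a_r)$ is $m_{a_r}(\gamma)$ and the mean of $P_{rk}$ is $\mu_{a_r}(\gamma)^k$. So in $\mathrm E_\gamma R$ we may substitute these means, at a total cost of at most $e^{-2L}$.

On $\mathcal E(\gamma)$ we have $|a_r-\alpha|\le K\delta$, and hence $|\mu_{a_r}(\gamma)|\le K\delta$. Extending the series beyond $k=q$ then costs at most $KT(K\delta)^q\le e^{-2L}$, and (C.1) applies. The complement of $\mathcal E(\gamma)$ contributes at most $e^{-2L}$ by (C.2). Since $\mathrm E_\gamma U(\cdot\,;\gamma)=0$, part (ii) follows. $\square$

**Lemma C.2 (Covering the mixtures).** *Fix $B,D>0$ and write $\dot p_{\theta,G}=p_{\theta,G}\langle V\rangle_{\theta,G}$. There is a deterministic finite set $\mathcal N$ of pairs $(\theta',G')$, with $|\theta'-\theta_0|\le B\delta$ and $\log|\mathcal N|\le K\mathcal H$, that has the following property. For each $(\theta,G)$ with $|\theta-\theta_0|\le B\delta$, some $(\theta',G')\in\mathcal N$ satisfies $|\theta-\theta'|\le e^{-DL}$ and*

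$$
|p_{\theta,G}-p_{\theta',G'}|(\mathbf z)+|\dot p_{\theta,G}-\dot p_{\theta',G'}|(\mathbf z)\le e^{-DL}p_{\gamma^*}(\mathbf z)
$$

*for all $\gamma^*\in\Gamma$ and all $\mathbf z\in\mathcal E(\gamma^*)$.*

**Proof.** Let $\mathbf z\in\mathcal E(\gamma^*)$ and $\gamma\in\Gamma$. By (B.1), $|\nabla\log p_\gamma|\le KT(|\gamma-\gamma^*|+\delta)$, and second derivatives are at most $KT$ on the complex neighborhood. For complex $\zeta$ with $|\zeta|\le\delta$, Taylor's formula and (B.2) give

$$
\log\frac{|p_{\theta,\alpha+\zeta}(\mathbf z)|}{p_{\gamma^*}(\mathbf z)}\le KL-cT|\gamma-\gamma^*|^2+KT\delta|\gamma-\gamma^*|\le KL .
$$

Also $|V|\le KT$ on this disc. Hence, as functions of the effect, $p_\gamma$ and $Vp_\gamma$ are holomorphic and bounded by $e^{KL}p_{\gamma^*}(\mathbf z)$ on every disc of radius $\delta$ centered in $\mathsf A$.

Divide $\mathsf A$ into at most $K/\delta$ intervals of length at most $\delta$. On each, the Taylor polynomials of degree $m$ at the midpoint approximate both functions within $2^{-m}e^{KL}p_{\gamma^*}(\mathbf z)$. A choice $m=O(L)$ makes this at most $e^{-(D+1)L}p_{\gamma^*}(\mathbf z)$.

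By Carathéodory's theorem, the restriction of $G$ to each interval can be replaced by a measure with at most $m+1$ atoms and the same moments of orders $0,\dots,m$. This replacement does not depend on $\mathbf z$ or $\gamma^*$. It uses $O(L/\delta)=O(\sqrt{TL})$ atoms in total.

Finally, $p_\gamma$ and $Vp_\gamma$ are Lipschitz on $\Gamma$ with constant $e^{KL}p_{\gamma^*}(\mathbf z)$. We may thus round $\theta$, the atoms, and the weight vector (in $\ell_1$) to nets of mesh $e^{-K'L}$, for a large constant $K'$. The number of outcomes is at most $\exp(K\sqrt{TL}\cdot L)=e^{K\mathcal H}$. $\square$

**Lemma C.3 (Tilting).** *Let $\bar p=n^{-1}\sum_ip_{\gamma_i}$. Let $\mathcal F$ be a deterministic finite set of pairs $(p,\phi)$, where $p$ is a positive probability density on paths and $|\phi|\le1$. For any $x>0$, with probability at least $1-2|\mathcal F|e^{-x}$, every pair in $\mathcal F$ satisfies*

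$$
\sum_i\log\frac{p(Z_i)}{\bar p(Z_i)}\ge-x\quad\Longrightarrow\quad\Big|\sum_i\phi(Z_i)-n\int\phi\,p\Big|\le3\sqrt{nx}.
$$

**Proof.** For $\xi=\pm\sqrt{x/n}$, consider the density $\tilde p=pe^{\xi\phi}/\int pe^{\xi\phi}$. By independence and the inequality between geometric and arithmetic means,

$$
\mathrm E\prod_i\frac{\tilde p(Z_i)}{\bar p(Z_i)}=\prod_i\int\frac{\tilde p\,p_{\gamma_i}}{\bar p}\le\Big(\int\tilde p\Big)^n=1 .
$$

By Markov's inequality and a union bound, with the stated probability $\sum_i\log(\tilde p/\bar p)(Z_i)\le x$ for all pairs and both signs.

Hoeffding's lemma gives $\log\int pe^{\xi\phi}\le\xi\int\phi\,p+\xi^2/2$. Under the premise, we obtain

$$
\xi\Big\{\sum_i\phi(Z_i)-n\int\phi\,p\Big\}\le2x+\frac{n\xi^2}2=\frac{5x}2 .
$$

Dividing by $|\xi|$ proves the claim. $\square$

**Lemma C.4 (The E-step).** *There are a constant $B$ and events $\Omega_n$, with $\mathrm P(\Omega_n)\to1$, on which $Z_i\in\mathcal E(\gamma_i)$ for all $i$ and the following hold for every choice of maximizers:*

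*(i) $\ell_n(\theta)<\ell_n(\theta_0)$ whenever $|\theta-\theta_0|>B\delta$;*

*(ii) if $|\theta-\theta_0|\le B\delta$, each support point of $\widehat G_\theta$ is within $K\delta$ of some $\alpha_i$;*

*(iii) if $|\theta-\theta_0|\le B\delta$ and $\ell_n(\theta)\ge\ell_n(\theta_0)-\mathcal H$, then*

$$
\Big|\sum_i\langle V\rangle_{\theta,\widehat G_\theta}(Z_i)-\sum_iV(Z_i;\gamma_i)+nT\tbinom{\bar{\mathcal I}}{0}(\theta-\theta_0)\Big|\le K\big(nT\delta|\theta-\theta_0|+\sqrt{nT}\,\epsilon_n\big).
$$

**Proof.** With probability at least $1-ne^{-\kappa L}\to1$, we have $Z_i\in\mathcal E(\gamma_i)$ for all $i$. We work on this event and intersect it with two more below.

*Step 1: proof of (i).* The density $\bar p$ is the mixture at $\theta_0$ over the empirical distribution of the true effects. Hence

$$
\ell_n(\theta_0)\ge\sum_i\log\bar p(Z_i)\ge\sum_i\log p_{\gamma_i}(Z_i)-n\log n. \tag{C.3}
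$$

By (B.2), $\ell_n(\theta)\le\sum_i\log p_{\gamma_i}(Z_i)+n(KL-cT|\theta-\theta_0|^2)$. This proves (i) for a large enough $B$.

*Step 2: concentration and proof of (ii).* Let $|\theta-\theta_0|\le B\delta$. Condition (3) at $\alpha=\alpha_i$, together with (B.2), gives

$$
p_{\theta,\widehat G_\theta}(Z_i)\ge n^{-1}p_{\theta,\alpha_i}(Z_i)\ge e^{-K_2L}p_{\gamma_i}(Z_i) \tag{C.4}
$$

for a constant $K_2$. By (B.2) again, there is a constant $B'$ such that

$$
\frac{p_{\theta,\alpha}(Z_i)}{p_{\theta,\widehat G_\theta}(Z_i)}\le e^{-2L}\qquad\text{whenever }|\alpha-\alpha_i|>B'\delta. \tag{C.5}
$$

Equality holds in (3) on the support of $\widehat G_\theta$. So no support point can be farther than $B'\delta$ from every $\alpha_i$, which proves (ii).

Define $\mathcal D_{\theta,G}=\langle V\rangle_{\theta,G}-R_\theta$. For $|\alpha-\alpha_i|\le B'\delta$, Lemma C.1(i) gives $|V(Z_i;\theta,\alpha)-R_\theta(Z_i)|\le KL$. For other $\alpha$ this difference is at most $KT$, and by (C.5) these values have conditional probability at most $e^{-2L}$. Therefore

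$$
\max_i|\mathcal D_{\theta,\widehat G_\theta}(Z_i)|\le K_3L-1 \tag{C.6}
$$

for a constant $K_3$. We enlarge $K_3$ so that $K_3L$ also dominates the first bound in Lemma C.1(i).

*Step 3: the mean under a fitted mixture.* Take $\mathcal N$ from Lemma C.2 with $D=K_2+4$. For $(\theta',G')\in\mathcal N$, let $\mathcal D^c_{\theta',G'}$ be $\mathcal D_{\theta',G'}$ with each coordinate clipped to $[-K_3L,K_3L]$.

Draw $\alpha\sim G'$ and then $Z\sim p_{\theta',\alpha}$. The variable $\mathcal D_{\theta',G'}(Z)$ is the conditional expectation of $V(Z;\theta',\alpha)-R_{\theta'}(Z)$ given $Z$. Its mean is thus bounded by Lemma C.1(ii).

The function $y\mapsto(|y|-K_3L)_+$ is convex. By Jensen's inequality and Lemma C.1(i) and (iii), clipping changes the mean of each coordinate by at most $e^{-L}$. Hence

$$
\Big|\int\mathcal D^c_{\theta',G'}\,p_{\theta',G'}\Big|\le KT\delta|\theta'-\theta_0|+Ke^{-L}. \tag{C.7}
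$$

*Step 4: cancellation.* Apply Lemma C.3 to the densities $p_{\theta',G'}$, for $(\theta',G')\in\mathcal N$, each paired with the coordinates of $\mathcal D^c_{\theta',G'}/(K_3L)$. Take $x=K_4\mathcal H$ with $K_4\ge2$ large. The event in that lemma then has probability tending to one, and we include it in $\Omega_n$.

Let $\theta$ be as in (iii), and let $(\theta',G')\in\mathcal N$ approximate $(\theta,\widehat G_\theta)$. By Lemma C.2 and (C.4), for every $i$,

$$
\Big|\frac{p_{\theta',G'}(Z_i)}{p_{\theta,\widehat G_\theta}(Z_i)}-1\Big|\le e^{-4L},\qquad |\mathcal D_{\theta',G'}(Z_i)-\mathcal D_{\theta,\widehat G_\theta}(Z_i)|\le KTe^{-4L}\le e^{-L}.
$$

The first bound and (C.3) give $\sum_i\log(p_{\theta',G'}/\bar p)(Z_i)\ge-\mathcal H-1\ge-x$. The second bound and (C.6) show that clipping is inactive at every $Z_i$. Lemma C.3 and (C.7) now yield

$$
\Big|\sum_i\mathcal D_{\theta,\widehat G_\theta}(Z_i)\Big|\le K\big(nT\delta|\theta-\theta_0|+L\sqrt{n\mathcal H}\big). \tag{C.8}
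$$

*Step 5: proof of (iii).* The vectors $R(Z_i)-V(Z_i;\gamma_i)$ are independent. By Lemma C.1 with $\theta=\theta_0$, their means are at most $e^{-L}$ in norm and their second moments are at most $KL^2$. By Chebyshev's inequality,

$$
\Big|\sum_i\{R(Z_i)-V(Z_i;\gamma_i)\}\Big|\le L\sqrt{n\mathcal H} \tag{C.9}
$$

with probability at least $1-K/\mathcal H\to1$. We include this event in $\Omega_n$.

Finally, Lemma C.1(i) gives

$$
\sum_iR_\theta(Z_i)=\sum_iR(Z_i)-nT\tbinom{\bar{\mathcal I}}{0}(\theta-\theta_0)+O(nT\delta|\theta-\theta_0|).
$$

Combining this with (C.8) and (C.9), and recalling that $L\sqrt{n\mathcal H}=\sqrt{nT}\,\epsilon_n$, proves (iii). $\square$
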